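\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\T{\mathbb T}
\def\E{\mathbb E}\def\A{\mathbb A}\def\M{\mathcal M}\def\cO{\mathcal O}
\def\cE{\mathcal E}\def\cH{\mathcal H}\def\m{\mathfrak m}
\def\sv{\mathsf v}\def\se{\mathsf e}\def\sT{\mathsf T}
\def\La{\Lambda}\def\la{\lambda}\def\ka{\kappa}\def\ov{\overline}
\def\rk{\operatorname{rk}}\def\tr{\operatorname{tr}}
\def\RHom{\operatorname{RHom}}\def\End{\mathcal E\!nd}\def\vir{{\rm vir}}

\title{Orientations and the sign problem\\ for toric Calabi--Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
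\maketitle

\begin{abstract}
Donaldson--Thomas invariants of a Calabi--Yau 4-fold $X$ depend on an orientation of a moduli stack. The general existence theorems for orientations are topological, and do not evaluate the orientation at a given sheaf. For a general toric $X$, the signs in the torus localization formula have therefore had to be guessed.

We determine these signs for every semiprojective toric Calabi--Yau 4-fold, for sheaves and complexes with proper support of any dimension, and for Hilbert schemes and stable pairs of points, curves and surfaces. The rule is that the determinant of a positively oriented half of the virtual tangent space at $E$ agrees modulo squares with $\det\RHom(E_0,E)$, up to a constant, where $E_0$ is any reference point in the same class. As an application we prove Monavari's conjecture on the signs of the four-legged DT4 vertex.

The proof is algebraic. It also shows, with no topological hypothesis, that the moduli stack is orientable whenever $X$ has a contracting $\C^*$-action under which the volume form has odd weight.
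\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

In this paper a \emph{Calabi--Yau 4-fold} is a connected, smooth, quasi-projective complex 4-fold $X$ with a nowhere vanishing algebraic 4-form $\Omega$. Write $\M$ for the moduli stack of perfect complexes on $X$ with proper support. The DT4 virtual classes of Borisov--Joyce \cite{BJ} and Oh--Thomas \cite{OT} depend on an orientation of $\M$. This raises three questions:
\begin{itemize}
\item[(i)] Does an orientation exist?
\item[(ii)] What data is needed to choose one?
\item[(iii)] What is its value at a given point of $\M$?
\end{itemize}
Joyce--Upmeier \cite{JU} answer (i) and (ii) for projective $X$, under a condition on the Steenrod square on $H^3(X,\Z)$. Karpov \cite{Ka} and Bojko \cite{Bo} treat noncompact $X$, and Karpov shows that some condition is needed there. These methods leave (iii) open in general.

Question (iii) is the one that arises in computations. If $X$ is toric, virtual localization \cite{OT} writes a DT4 invariant as a sum over torus-fixed points. Each term is easy to find up to sign, and the sign is the value of the orientation. The state of this \emph{sign problem} is as follows.
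\begin{itemize}
\item[(a)] For points in $\C^4$, a sign rule was proposed by Nekrasov--Piazzalunga \cite{NP1} and proved by Kool--Rennemo \cite{KR}.
\item[(b)] For curves, signs were found experimentally by Cao--Kool \cite{CK}. A rule was conjectured by Cao--Kool--Monavari \cite{CKM} for vertices with at most two legs, and by Monavari \cite{Mo} in general.
\item[(c)] For surfaces, the vertex formalism of Bae--Kool--Park leaves the signs undetermined \cite[Rem.~2.14]{BKP}. Nekrasov--Piazzalunga \cite{NP2} conjecture a formula on grounds of covariance. The global edge and face signs are still described as conjectural in \cite{PSY}.
\item[(d)] If $X$ is the total space of $K_Y$ for a 3-fold $Y$, there is an explicit orientation, which Karpov \cite{Ka} compares with that of \cite{JU}. A general toric Calabi--Yau 4-fold is not of this form.
\end{itemize}
We solve the sign problem in all these cases by a single formula.

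Let a torus $\T$ with character lattice $\La$ act on $X$, with $\Omega$ an eigenvector. For $P=\sum n_\la t^\la$ in $R=\Z[\La]$ put
\[
\ov P=\sum n_\la t^{-\la},\qquad \rk P=\sum n_\la\in\Z,\qquad c_1(P)=\sum n_\la\la\in\La .
\]
Write $\ka=c_1^\T(TX)\in\La$ and $P^\dagger=t^\ka\ov P$. If $E,F$ are equivariant complexes and one has proper support, the character $\chi(E,F)\in R$ of $\RHom(E,F)$ satisfies $\chi(F,E)=\chi(E,F)^\dagger$ by Serre duality.

A \emph{half} of $P$ is an element $V\in R$ with $V+V^\dagger=P$. Suppose $\ka\notin2\La$. As we explain in \S\ref{s3}, each half $V$ of $\chi(E,E)$ determines an orientation $o_V$ of $\M$ at the point $E$. It depends only on $c_1(V)$ modulo $2\La$, and is reversed when $c_1(V)$ changes by $\ka$.

Call a $\C^*$-action on $X$ \emph{contracting} if there is a proper equivariant morphism $X\to X_0$ to a separated variety on which the action extends to a morphism $\C\times X_0\to X_0$. Our main theorem, proved in \S\ref{s5}, takes $\T=\C^*$ and $\La=\Z$.

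\begin{thm}\label{t1}
Let $X$ be a Calabi--Yau $4$-fold with a contracting $\C^*$-action under which $\Omega$ has odd weight.

\smallskip\noindent{\bf(a)} The stack $\M$ is orientable.

\smallskip\noindent{\bf(b)} Let $o$ be any orientation of $\M$. Let $E_0,E$ be equivariant objects in the same connected component of $\M$, and let $V_0,V$ be halves of $\chi(E_0,E_0)$ and $\chi(E,E)$. If $o(E_0)=\epsilon\,o_{V_0}$ with $\epsilon=\pm1$, then
\[
o(E)=\epsilon\,(-1)^m\,o_V,\qquad m=c_1\bigl(V-V_0+\chi(E_0,E-E_0)\bigr).
\]
\end{thm}

Now let $X$ be toric, with dense torus $\T=(\C^*)^4$. We assume that $X$ is \emph{semiprojective}: it has a fixed point and is projective over $\operatorname{Spec}H^0(\cO_X)$. These are the symplectic quotients studied in \cite{NP2}. Let $T=\ker\ka$ be the subtorus preserving $\Omega$. At a fixed point $v\in X$, write $t_1,\ldots,t_4$ for the characters of the coordinate functions, so that $t^\ka=(t_1t_2t_3t_4)^{-1}$. Put $P_J=\prod_{j\in J}(1-t_j)$.

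By a \emph{pair} we mean a complex $E=[\cO_X\to F]$ with $F$ a sheaf of proper support. This covers Hilbert schemes of points, curves and surfaces, and the stable pairs of \cite{CK,BKP}. An orientation of $\M$ orients all these spaces, as in \S\ref{s22}.

\begin{thm}\label{t2}
Let $X$ be a semiprojective toric Calabi--Yau $4$-fold, and $o$ any orientation of $\M$. Let $E_0,E$ be $\T$-equivariant objects of $\M$, or $\T$-equivariant pairs, with the same compactly supported Chern character. Let $V_0,V$ be halves of their virtual tangent spaces, and write $o(E_0)=\epsilon\,o_{V_0}$.

\smallskip\noindent{\bf(a)} There is a unique $m\in\Z_2$ with
\begin{equation}\label{e1}
c_1\bigl(V-V_0+\chi(E_0,E-E_0)\bigr)\equiv m\,\ka\pmod{2\La},
\end{equation}
and $o(E)=\epsilon(-1)^mo_V$.

\smallskip\noindent{\bf(b)} For pairs, let $Z_v^0,Z_v$ be the characters of the sections of $F_0,F$ over the affine chart at $v$, regarded as rational functions. Then
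\begin{equation}\label{e2}
\chi(E_0,E-E_0)=-\sum_v\bigl(1-\ov{P_{1234}}\,\ov{Z^0_v}\bigr)\bigl(Z_v-Z_v^0\bigr).
\end{equation}

\noindent{\bf(c)} Suppose the deformation and obstruction spaces of the pair $E$ have no $T$-invariants, and $V$ has no weights in $\Z\ka$. Then $E$ contributes $\epsilon(-1)^m/e_T(V)$ to the localization formula.
\end{thm}

So the signs in each class are determined up to the one overall sign that must remain free. For a fixed locus of positive dimension, part (a) gives the orientation at a $\T$-fixed point, and hence along the whole connected component.

For curves the rule becomes a product over vertices and edges. A $\T$-fixed pair with $\dim F\le1$ has a plane partition $\la_e$ on each compact edge $e$. If the pair is an ideal sheaf, it also has a solid partition $\pi_v$ at each vertex $v$, whose legs are given by the $\la_e$. Number the four directions at each vertex in any order. On each edge, label the tangent direction 1 and the normal directions $2,3,4$ in any order, and let $m_2,m_3,m_4$ be the normal degrees. No compatibility between these choices is needed. They define halves $\sv_v,\se_e$ of the vertex and edge terms, recalled in \S\ref{s43}.

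For a finite solid partition $\rho$ put $\mu(\rho)=\#\{b\in\rho:b_1=b_2=b_3<b_4\}$. Let $\pi^N$ and $\pi_a^N$ be the parts of $\pi$ and of its $a^{\rm th}$ leg inside $[0,N]^4$, for $N\gg0$. Define
\begin{align*}
\sigma(\pi)&=\mu(\pi^N)-\textstyle\sum_{a=1}^4\mu(\pi_a^N),\\
\sigma(\la)&=m_4|\la|+\#\{(b_2,b_3,b_4)\in\la:b_2=b_3<b_4\}.
\end{align*}

\begin{thm}\label{t3}
Let $X,o$ be as in Theorem {\rm\ref{t2}}, and consider $\T$-fixed ideal sheaves or stable pairs with $\dim F\le1$, $[F]=\beta$ and $\chi(F)=n$. There is a sign $\epsilon$, depending only on $o,\beta,n$, such that:

\smallskip\noindent{\bf(a)} The orientation at such a point is $\epsilon(-1)^{\sum_em_4|\la_e|}o_V$, where $V=\sum_v\sv_v+\sum_e\se_e$.

\smallskip\noindent{\bf(b)} The contribution of a fixed point of the Hilbert scheme is
\[
\epsilon\prod_v\frac{(-1)^{\sigma(\pi_v)}}{e_T(\sv_v)}\prod_e\frac{(-1)^{\sigma(\la_e)}}{e_T(\se_e)}.
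\]
\end{thm}

\begin{rem}
{\bf(i)} Part (b) proves the vertex conjecture of Monavari \cite[\S2.4]{Mo}, with any number of legs, and gives the matching edge signs; compare the edge rule proposed in \cite{Mo}. His vertex sign has an extra term $|\pi_v|$. Together with the Euler characteristics of the edges these terms add up to $n$, and so are absorbed in $\epsilon$. For $X=\C^4$ we recover the sign rule of \cite{NP1,KR} by a different proof.

\smallskip\noindent{\bf(ii)} Theorems \ref{t1}(b), \ref{t2} and \ref{t3} hold for \emph{every} orientation of $\M$, including those of \cite{Bo,Ka}. For toric $X$, existence of an orientation already follows from those papers. The new content of Theorem \ref{t1}(a) is that it needs no condition on $H^3_c(X,\Z)$.

\smallskip\noindent{\bf(iii)} Our method says nothing about compact $X$, or about actions with $\ka\in2\La$. We have not compared (\ref{e1}) with the prescription for faces in \cite{NP2}. By Theorem \ref{t2}, any proposed rule comes from an orientation of $\M$ if and only if it satisfies (\ref{e1}).
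\end{rem}

Here is the idea of the proof. The $\C^*$-action degenerates any object to an equivariant one. There, Serre duality pairs the weights $\la$ and $\ka-\la$, which are distinct, so an orientation is just a parity. Two degenerations of one object differ by retwisting the summands of a common limit, and (\ref{e1}) is exactly the condition that retwisting should not change the orientation.

Sections \ref{s2}--\ref{s3} give background and define this parity. Section \ref{s4} deduces Theorem \ref{t2} from Theorem \ref{t1}, and computes the signs of orientations under direct sums. Theorems \ref{t1} and \ref{t3} are proved in \S\ref{s5} and \S\ref{s6}.

\section{Background on DT4 orientations}\label{s2}

\subsection{Quadratic complexes}

\begin{dfn}
A \emph{quadratic complex} on a $\C$-scheme $B$ is a perfect complex $\E$ with a nondegenerate symmetric pairing $\E\otimes\E\to\cO_B[-4]$. The pairing induces a nondegenerate form on the line bundle $\det\E$. An \emph{orientation} is a vector of unit length, as in \cite{BJ,OT}. Orientations form a principal $\Z_2$-bundle $O(\E)\to B$, compatible with base change.
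\end{dfn}

We use graded determinant lines with the Koszul sign rule \cite{KM}. All our quadratic complexes will have even rank, so orientations $o_1,o_2$ of $\E_1,\E_2$ have a commutative and associative product $o_1o_2$, which orients $\E_1\oplus\E_2$.

Suppose $\E=\A\oplus\A'$ with both summands isotropic. Then $\A'\cong\A^\vee[-4]$, and evaluation trivializes $\det\A\otimes\det\A'$. We normalize the form on $\det\E$, by a sign depending only on the rank, so that this trivialization is an orientation $o_\A$. Then
\begin{equation}\label{e21}
o_{\A_1\oplus\A_2}=o_{\A_1}o_{\A_2},\qquad o_{\A'}=(-1)^{\rk\A}o_\A .
\end{equation}
For the second equation, note that the ratio of $o_{\A'}$ to $o_\A$ is locally constant in the perfect complex $\A$, so it depends only on $\rk\A$. It is multiplicative, and equals $-1$ for the two isotropic lines in a hyperbolic plane.

\subsection{Complexes, direct sums and pairs}\label{s22}

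A \emph{family} over a finite type $\C$-scheme $B$ is a perfect complex $E$ on $X\times B$ with support proper over $B$. Serre duality and $\Omega$ make the relative $\RHom(E,E)$ into a quadratic complex $\E(E)$. Write $O(E)=O(\E(E))$. An orientation of $\M$ is a choice of section of $O(E)$ for every family, compatible with isomorphisms and base change. Its virtual tangent space at $E$ is $T^\vir=-[\E(E)]$.

The complex $\E(E\oplus F)$ is the orthogonal sum of $\E(E)$, $\E(F)$ and the hyperbolic complex $\RHom(E,F)\oplus\RHom(F,E)$. As in \cite{CGJ}, for $o\in O(E)$ and $o'\in O(F)$ we obtain
\begin{equation}\label{e22}
o\star o'=o\,o'\,o_{\RHom(E,F)}\in O(E\oplus F).
\end{equation}

Next let $E=[\cO_X\xrightarrow{s}F]$ be a pair, with $F$ in degree 1. The trace-free part $\End_0(E)$ of its derived endomorphisms is supported on $\operatorname{supp}F$. The relevant quadratic complex is $\E_0(E)=R\Gamma(\End_0(E))$, and
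\begin{equation}\label{e23}
T^\vir=-[\E_0(E)]=\chi(\cO_X,F)+\chi(\cO_X,F)^\dagger-\chi(F,F).
\end{equation}
We recall how $\M$ orients pairs; compare \cite{Bo,Ka}. Replace $s$ by $zs$ for $z\in\C$. Double covers of $\C$ are trivial, so this identifies the orientations at $z=1$ and $z=0$. At $z=0$, writing $F'=F[-1]$, we have
\[
\End_0(\cO_X\oplus F')\cong\End(F')\oplus(F'\oplus F'^\vee).
\]
The form on the first summand is $\tr(ab)+\tr(a)\tr(b)$. Since $F'$ has rank zero, $a\mapsto a+\frac12\tr(a)\,{\rm id}$ identifies it with the usual form. So an orientation $o$ of $\M$ gives an orientation $o(F')\,o_{R\Gamma(F')}$ at $z=0$, and hence an orientation $o(E)$ at $z=1$. This construction works in families.

\section{Orientations and torus weights}\label{s3}

\subsection{The parity of an orientation}

Let $\E$ be a $\T$-equivariant quadratic complex over a point, whose pairing identifies the weight spaces $\E_\la$ and $\E_{\ka-\la}$ as duals. Assume $\ka\notin2\La$, so the involution $\la\mapsto\ka-\la$ is free. In particular $\rk\E$ is even.

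\begin{dfn}\label{d31}
Choose $\Sigma\subset\La$ containing one weight from each orbit of the involution. Then $\A_\Sigma=\bigoplus_{\la\in\Sigma}\E_\la$ is an isotropic summand with isotropic complement. Define an injective map $w:O(\E)\to\La/2\La$ by
\[
w(o_{\A_\Sigma})=c_1(\A_\Sigma),\qquad w(-o_{\A_\Sigma})=c_1(\A_\Sigma)+\ka.
\]
Replacing $\la\in\Sigma$ by $\ka-\la$ multiplies $o_{\A_\Sigma}$ by $(-1)^r$, where $r=\rk\E_\la$, by (\ref{e21}). It changes $c_1(\A_\Sigma)$ by $r(\ka-2\la)$. So $w$ is independent of $\Sigma$.

Any two halves of $[\E]$ differ by $W-W^\dagger$ for some $W\in R$, and $c_1(W-W^\dagger)\equiv(\rk W)\ka$ modulo $2\La$. So for each half $V$ there is a unique $o_V\in O(\E)$ with $w(o_V)=c_1(V)$, and
\begin{equation}\label{e31}
o_{V+W-W^\dagger}=(-1)^{\rk W}o_V.
\end{equation}
We use the same notation $o_V$ when $V$ is a half of $T^\vir=-[\E]$.
\end{dfn}

\begin{lem}\label{l32}
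{\bf(a)} We have $w(o_1o_2)=w(o_1)+w(o_2)$, and $w(o_\A)=c_1(\A)$ for any equivariant isotropic splitting $\E=\A\oplus\A'$.

\smallskip\noindent{\bf(b)} In a family over a base with trivial $\T$-action, $w$ is locally constant on $O(\E)$.

\smallskip\noindent{\bf(c)} If $\xi$ is a cocharacter with $\langle\xi,\ka\rangle$ odd, the parity for the $\C^*$-action $\xi$ is $\langle\xi,w\rangle$.

\smallskip\noindent{\bf(d)} For equivariant objects $E,F$ of $\M$,
\begin{equation}\label{e32}
w(o\star o')=w(o)+w(o')+c_1\chi(E,F).
\end{equation}
For an equivariant pair $E=[\cO_X\to F]$ and an orientation $o$ of $\M$,
\begin{equation}\label{e33}
w(o(E))=w(o(F[-1]))+c_1\chi(\cO_X,F).
\end{equation}
\end{lem}

\begin{proof}
For (a), use one $\Sigma$ for both summands, and split $\A$ into weight spaces. For (b), $o_{\A_\Sigma}$ is a section over the whole base, and the ranks of the weight spaces are locally constant. For (c), take $\Sigma=\{\la:2\langle\xi,\la\rangle>\langle\xi,\ka\rangle\}$. Part (d) follows from (a), (b) and \S\ref{s22}.
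\end{proof}

Write $\m\subset R$ for the kernel of $\rk$. We will often use that $c_1$ vanishes on $\m^2$.

\subsection{Virtual localization}

Suppose $\ka$ is primitive and $T=\ker\ka$. For $V=\sum n_\la t^\la$ put
\[
e_T(V)=\prod_{\la\notin\Z\ka}(\la|_T)^{n_\la},\qquad\nu(V)=\sum_{j\ge0}n_{-j\ka}.
\]
If $V|_T$ has no constant term, $e_T(V)$ is its usual equivariant Euler class.

\begin{lem}\label{l33}
Let $E$ be a $\T$-fixed pair whose deformation and obstruction spaces have no $T$-invariants, and let $V$ be a half of $T^\vir$. If the orientation at $E$ is $o_V$, then $E$ contributes $(-1)^{\nu(V)}/e_T(V)$ to the localization formula. This holds up to a universal sign depending only on the virtual dimension, which we fix by convention.
\end{lem}

\begin{proof}
By \cite[Th.~7.1]{OT} the contribution is $1/\sqrt e_T(T^\vir)$. First let $V$ be the class of an isotropic summand as in Definition \ref{d31}, represented by a three-term complex of representations with no $T$-invariants. By the definition of $\sqrt e_T$, we have $\sqrt e_T(T^\vir)=\pm e_T(V)$, with a sign depending only on the three dimensions. Both sides are unchanged by adding acyclic complexes, so the sign depends only on $\rk V$.

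Adding $W-W^\dagger$, where $W$ has no weights in $\Z\ka$, multiplies both $o_V$ and $e_T(V)$ by $(-1)^{\rk W}$. This proves the lemma when $V$ has no weights in $\Z\ka$.

In general let $V^f$ be the part of $V$ with weights in $\Z\ka$. By hypothesis $V^f+V^{f\dagger}=0$. Hence $V^f=W-W^\dagger$ for $W=\sum_{j\ge0}n_{-j\ka}t^{-j\ka}$, which has rank $\nu(V)$. Now apply (\ref{e31}).
\end{proof}

The same proof applies to stable sheaves, after removing $\operatorname{Ext}^0\oplus\operatorname{Ext}^4$ from $\E$. This changes a half by the trivial character, and does not affect $c_1$.

\section{Applications to toric Calabi--Yau 4-folds}\label{s4}

Throughout this section $X$ is a semiprojective toric Calabi--Yau 4-fold. We use the following standard facts, for which see \cite{HS}.
\begin{itemize}
\item[(T1)] Cocharacters in the interior of the support of the fan are contracting. They fill an open cone, so they represent every class in $\La^\vee/2\La^\vee$.
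\item[(T2)] The union $C$ of the compact toric strata is a deformation retract of $X$. It contains every proper closed subset invariant under such a cocharacter. It is paved by invariant affine cells, one for each fixed point $v$, whose closures $C_v$ are smooth toric subvarieties. The classes $[C_v]$ form a basis of $H_*(X,\Z)$.
\end{itemize}
By (T2), the classes $e_v=[\cO_{C_v}]$ generate the Grothendieck group $K$ of $\T$-equivariant complexes with proper support as an $R$-module. They are a basis, as their restrictions to the fixed points form a triangular matrix with nonzero diagonal.

\subsection{The sign rule for all classes}

\begin{prop}\label{p41}
Two objects lie in the same connected component of $\M$ if and only if they have the same compactly supported Chern character. Every component contains a $\T$-equivariant object. Two $\T$-equivariant objects lie in the same component if and only if their classes differ by an element of $\m K$.
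\end{prop}

\begin{proof}
The middle term of an exact triangle deforms to the direct sum of the outer terms. So $\pi_0(\M)$ is a group under direct sum, and a quotient of the Grothendieck group of complexes with proper support. By Lemma \ref{l51}(a) below, every object deforms to one supported on $C$. Hence the $\cO_{C_v}$ generate $\pi_0(\M)$. The Chern character is locally constant on $\M$, and the ${\rm ch}(\cO_{C_v})$ are linearly independent, as their leading terms are the $[C_v]$. So $\pi_0(\M)$ is free on the $\cO_{C_v}$, and all three claims follow.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{t2}}]
First let $E_0,E$ be objects of $\M$. They lie in one component by Proposition \ref{p41}. We claim that in $\La/2\La$ we have
\begin{equation}\label{e41}
w(o(E))-w(o(E_0))=c_1\chi(E_0,E-E_0).
\end{equation}
By Theorem \ref{t1}(b) and Lemma \ref{l32}(c), this holds after pairing with any contracting $\xi$ for which $\langle\xi,\ka\rangle$ is odd. By (T1) these span $\La^\vee/2\La^\vee$, which proves (\ref{e41}).

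For pairs we have $\chi(E_0,E-E_0)=\chi(F_0,F-F_0)-\chi(\cO_X,F-F_0)$. So (\ref{e41}) for $F_0[-1],F[-1]$ and (\ref{e33}) give (\ref{e41}) for $E_0,E$.

Now $w(o(E))-c_1(V)$ is $0$ or $\ka$ according as $o(E)=o_V$ or $o(E)=-o_V$, and similarly for $E_0$. This gives (a). Part (b) is the K-theoretic localization formula on $X$, since the derived fibre of $F$ at $v$ has character $P_{1234}Z_v$. Part (c) follows from (a) and Lemma \ref{l33}.
\end{proof}

\subsection{Signs for direct sums}

Joyce--Upmeier \cite[\S13.2]{JU} point out that it would be useful to know the signs relating orientations under direct sums. In the toric case we can write them down.

Order the fixed points, and choose a half $V_v$ of each $\chi(e_v,e_v)$. Define a form $S:K\times K\to R$, sesquilinear like $\chi$, by taking $S(e_u,e_v)$ to be $\chi(e_u,e_v)$ if $u<v$, to be $V_v$ if $u=v$, and to be $0$ if $u>v$. Then
\begin{equation}\label{e42}
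S(E,F)+S(F,E)^\dagger=\chi(E,F).
\end{equation}
The integer $\rk S(E,F)$ depends only on the classes of $E,F$ in $K/\m K=\pi_0(\M)$, so it is defined for all objects of $\M$.

\begin{cor}
There is a unique orientation $o$ of $\M$ with $o(E)=o_{S(E,E)}$ for all $\T$-equivariant $E$. For all objects $E,F$ it satisfies
\[
o(E\oplus F)=(-1)^{\rk S(F,E)}\,o(E)\star o(F).
\]
\end{cor}

\begin{proof}
Let $D=E-E_0\in\m K$. Then $S(D,D)\in\m^2$ and $S(D,E_0)\in\m$, so by (\ref{e42}),
\[
c_1S(E,E)-c_1S(E_0,E_0)=c_1S(E_0,D)+c_1S(D,E_0)\equiv c_1\chi(E_0,D).
\]
Comparing with (\ref{e41}), an orientation which equals $o_{S(E,E)}$ at one equivariant point of a component does so at all of them. Existence and uniqueness follow from Theorem \ref{t1}(a) and Proposition \ref{p41}.

The direct sum formula may be checked on equivariant objects. There it follows from (\ref{e31}), (\ref{e32}) and
\[
S(E+F,E+F)=S(E,E)+S(F,F)+\chi(E,F)+S(F,E)-S(F,E)^\dagger.\qedhere
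\]
\end{proof}

\subsection{Vertex and edge terms for curves}\label{s43}

Let $[\cO_X\to F]$ be a $\T$-fixed ideal sheaf or stable pair with $\dim F\le1$. In each chart, define for a rational function $Z$
\[
\sT(Z)=Z+Z^\dagger-\ov{P_{1234}}Z\ov Z,\qquad u(Z)=Z-\ov{P_{123}}Z\ov Z .
\]
By (\ref{e23}) and localization, $T^\vir=\sum_v\sT(Z_v)$.

Fix a vertex $v$. Let $Z_{\la_a}$ be the character of the plane partition on the $a^{\rm th}$ edge, in the three variables other than $t_a$, and put $L_a=Z_{\la_a}/(1-t_a)$. Then $Z_v-\sum_aL_a$ is a Laurent polynomial. For $N\gg0$ put
\[
\tau_a=t_a^{N+1}L_a,\qquad Y_a=L_a-\tau_a,\qquad Z^N=Z_v-\textstyle\sum_a\tau_a,\qquad D_a=Z^N-Y_a.
\]
For an ideal sheaf, $Z^N$ and $Y_a$ are the characters of $\pi^N$ and $\pi_a^N$. Following Monavari \cite[\S2.4]{Mo}, where it is written ${\sv^4_\pi}'$, define
\begin{align}
\sv_v&=u(Z^N)-\textstyle\sum_au(Y_a)-Q_v,\label{e43}\\
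Q_v&=\ov{P_{123}}\Bigl(\sum_{a\ne b\le3}\tau_a\ov{\tau_b}+\sum_{a\le3}(\tau_a\ov{D_a}+\ov{\tau_a}D_a)\Bigr)+\ov{P_{1234}}\,\ov{\tau_4}\Bigl(D_4+\sum_{a\le3}\tau_a\Bigr).\nonumber
\end{align}
The first sum in $Q_v$ is over ordered pairs. Every term is a Laurent polynomial.

Now fix a compact edge $e\cong\mathbb P^1$, with normal bundle $N_2\oplus N_3\oplus N_4$ of degrees $m_2+m_3+m_4=-2$. If the characters at one end are $t_a$, those at the other are $t_1'=t_1^{-1}$ and $t_a'=t_at_1^{-m_a}$. Let $L,L'$ be the legs of $\la=\la_e$ at the two ends, and put $G=Z_\la-\ov{P_{23}}Z_\la\ov{Z_\la}$. Define
\begin{equation}\label{e44}
\se_e=u(L)+u(L')=\frac{G(t_2,t_3,t_4)}{1-t_1}+\frac{G(t_2',t_3',t_4')}{1-t_1^{-1}}.
\end{equation}
This is the Euler characteristic on $e$ of the class obtained by substituting $N_a^\vee$ for $t_a$ in $G$.

\section{Proof of Theorem \ref{t1}}\label{s5}

Here $\T=\C^*$, $R=\Z[t^{\pm1}]$ and $\ka$ is odd. So $w:O(E)\to\Z_2$ is a bijection for each equivariant object $E$.

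\subsection{Equivariant degenerations}

We use the following extension property. Let a torus act on a smooth variety $Y$, with $U\subset Y$ open and $Z\subset Y$ closed, both invariant. Then any bounded equivariant coherent complex on $U$ supported on $Z\cap U$ extends to one on $Y$ supported on $Z$. Indeed, it is represented by a complex of sheaves supported on $Z\cap U$, and restriction to $U$ is a Serre quotient of the category of equivariant coherent sheaves supported on $Z$; see \cite{Th}. The extension is perfect, as $Y$ is smooth.

Let $E$ be a family over a smooth variety $B$. A \emph{degeneration} of $E$ is a $\C^*$-equivariant family $\cE$ over $B\times\C$ with an isomorphism $\cE|_{B\times\{1\}}\cong E$. Here $\C^*$ acts on $X$ as given, trivially on $B$, and by multiplication on $\C$. Then $\cE_0=\cE|_{B\times\{0\}}$ is a family of equivariant objects.

\begin{lem}\label{l51}
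{\bf(a)} Every family over a smooth variety has a degeneration.

\smallskip\noindent{\bf(b)} Let $\cE,\cE'$ be degenerations of one object $E$. Let $(\C^*)^2$ act on $\C^2$ coordinatewise, and on $X$ through the product map to $\C^*$. Then there is an equivariant family $\cH$ over $\C^2$, with coordinates $x,y$, such that $\cH|_{x=1}\cong\cE$ and $\cH|_{y=1}\cong\cE'$, compatibly with the identifications with $E$ at $(1,1)$.
\end{lem}

\begin{proof}
(a) Translating $E$ by the action gives an equivariant family over $B\times\C^*$. Let $p:X\to X_0$ be as in the definition of a contracting action, and let $Z\subset X\times B$ be the support of $E$. The morphism
\[
Z\times\C\longrightarrow X_0\times B\times\C,\qquad(q,b,z)\longmapsto(z\cdot p(q),b,z)
\]
has source proper over $B\times\C$. So its image is closed, invariant and proper over $B\times\C$. The same holds for the preimage of this image in $X\times B\times\C$, which contains the support of the translated family. Now apply the extension property.

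(b) Pull back $\cE$ and $\cE'$ along $(x,y)\mapsto xy$. The pullbacks are equivariant, and are identified over $xy\ne0$. Glue the first over $x\ne0$ to the second over $y\ne0$. This gives an equivariant family over $\C^2\setminus\{0\}$. Its support lies in the pullback of $\operatorname{supp}\cE\cup\operatorname{supp}\cE'$, which is proper over $\C^2$. Extend it over the origin.
\end{proof}

The construction in (b) is the one used in the study of S-completeness by Alper, Halpern-Leistner and Heinloth \cite{AHLH}. Part (a) implies that $\rk\E(E)$ is even for every object $E$.

\subsection{Orientations at equivariant objects}

Let $N$ be the Grothendieck group of equivariant complexes with proper support, modulo the radical of $\chi$. It is an $R$-module. In a family of equivariant objects over a connected base with trivial action, the class in $N$ is constant, since pairings with fixed objects are constant.

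Choose a representative $E_*$ of each coset of $(t-1)N$. For $E$ in that coset, set $q(E)=c_1\chi(E_*,E-E_*)\bmod2$. If $E_0,E$ lie in the same coset then $\chi(E_0-E_*,E-E_0)\in\m^2$, so
\begin{equation}\label{e51}
q(E)-q(E_0)=c_1\chi(E_0,E-E_0).
\end{equation}
For an equivariant object $E$, define $s(E)\in O(E)$ by $w(s(E))=q(E)$.

\begin{lem}\label{l52}
{\bf(a)} The orientations $s(E)$ vary continuously in families of equivariant objects over a base with trivial action.

\smallskip\noindent{\bf(b)} Let $H_k$, for $k\in\Z$, be equivariant objects, almost all zero. Then $s(\bigoplus H_k)=s(\bigoplus t^kH_k)$ as orientations at the common underlying object.
\end{lem}

\begin{proof}
Part (a) holds as $w$ and $q$ are both locally constant. For (b) it suffices, by induction, to show $s(F\oplus G)=s(F\oplus tG)$.

Take $o\in O(F)$ and $o'\in O(G)$. The element $o\star o'$ does not depend on equivariant structures, and twisting $G$ does not change the action on $\E(G)$. So by (\ref{e32}), replacing $G$ by $tG$ changes the parity of $o\star o'$ by
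\[
c_1\bigl((t-1)\chi(F,G)\bigr)=\rk\chi(F,G).
\]
By (\ref{e51}) it changes $q$ by
\[
c_1\chi\bigl(F+G,(t-1)G\bigr)=\rk\chi(F,G)+\rk\chi(G,G).
\]
As $\rk\chi(G,G)$ is even, the two changes agree.
\end{proof}

\subsection{Construction of the orientation}

Let $E$ be any object of $\M$, and choose a degeneration $\cE$. The double cover $O(\cE)\to\C$ is trivial, so it identifies $O(E)$ with $O(\cE_0)$. Define $o(E)\in O(E)$ to correspond to $s(\cE_0)$, and let $\gamma(E)\in N/(t-1)N$ be the class of $\cE_0$.

\medskip\noindent\emph{Step 1: $o(E)$ and $\gamma(E)$ are independent of $\cE$.}
Let $\cE'$ be another degeneration, and take $\cH$ as in Lemma \ref{l51}(b). The cover $O(\cH)\to\C^2$ is trivial, so we may compare the two definitions of $o(E)$ at the fibre $H$ of $\cH$ over the origin.

The subgroup $G_1=\{(1,z)\}$ fixes the $x$-axis pointwise. Along that axis $\cH$ is a family of $G_1$-equivariant objects joining $\cE_0$ to $H$. By Lemma \ref{l52}(a), $s(\cE_0)$ is carried to $s(H)$, computed with the $G_1$-action. In the same way, $s(\cE_0')$ is carried along the $y$-axis to $s(H)$, computed with the action of $G_2=\{(z,1)\}$.

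The subgroup $\{(z,z^{-1})\}$ acts trivially on $X$, so it splits $H$ into weight spaces $H_k$. The two equivariant structures on $H$ are then $\bigoplus H_k$ and $\bigoplus t^kH_k$. They give the same orientation by Lemma \ref{l52}(b), and the same class in $N/(t-1)N$. This proves Step 1.

In particular $o$ is compatible with isomorphisms of objects.

\medskip\noindent\emph{Step 2: $o$ is continuous and $\gamma$ is locally constant.}
Let $E$ be a family over $B$. If $B$ is smooth, choose a degeneration $\cE$ over $B\times\C$. By Lemma \ref{l52}(a), $s(\cE_0)$ is a continuous section of $O(\cE)$ over $B\times\{0\}$. It extends uniquely to $B\times\C$, and by Step 1 its value at $(b,1)$ is $o(E_b)$. Also $\gamma(E_b)$ is locally constant.

In general, choose a proper surjection $B'\to B$ with $B'$ smooth. The graphs of $o$ and $-o$ over $B'$ are closed. Their images in $O(E)$ are the graphs of $o$ and $-o$ over $B$, which are therefore closed too. These are complementary, so they are open, and $o$ is a section over $B$. The same argument shows that $\gamma$ is locally constant on $B$.

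Thus $o$ is an orientation of $\M$. This proves Theorem \ref{t1}(a).

\medskip\noindent\emph{Step 3: the formula.}
If $E$ is equivariant we may use the constant degeneration. So $o(E)=s(E)$, and $\gamma(E)$ is the class of $E$. If $E_0,E$ are equivariant and lie in one component of $\M$, then $\gamma(E_0)=\gamma(E)$ by Step 2. Hence (\ref{e51}) gives
\[
w(o(E))-w(o(E_0))=c_1\chi(E_0,E-E_0)\quad\text{in }\Z_2.
\]
Any other orientation equals $\pm o$ on this component, and so satisfies the same equation. Since $w(o_V)=c_1(V)$, this is Theorem \ref{t1}(b).\qed

\begin{rem}
The proof applies unchanged to $\Gamma$-equivariant complexes, where $\Gamma$ is a finite group that preserves $\Omega$ and commutes with $\C^*$. So Theorem \ref{t1} also holds for orbifolds such as $[\C^4/\Gamma]$ with $\Gamma\subset{\rm SL}(4,\C)$ diagonal.
\end{rem}

\section{Proof of Theorem \ref{t3}}\label{s6}

We use the notation of \S\ref{s43}, and identify $\La$ with $H^2_\T({\rm pt},\Z)$. Congruences are modulo $2\La$. Integrals and Chern classes are $\T$-equivariant unless we say otherwise.

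\subsection{Proof of part (a)}

\noindent\emph{Step 1: $V$ is a half of $T^\vir$.}
For any rational function $A$ we have
\[
(\ov{P_{123}}A)^\dagger=-t_4^{-1}\ov{P_{123}}\,\ov A,\qquad(\ov{P_{1234}}A)^\dagger=\ov{P_{1234}}\,\ov A.
\]
Hence $u(Z)+u(Z)^\dagger=\sT(Z)$, and
\[
Q_v+Q_v^\dagger=\ov{P_{1234}}\Bigl(\sum_{a\ne b}\tau_a\ov{\tau_b}+\sum_a(\tau_a\ov{D_a}+\ov{\tau_a}D_a)\Bigr),
\]
where now $a,b$ run from 1 to 4. Substituting $Z_v=Z^N+\sum\tau_a$ and $L_a=Y_a+\tau_a$ gives
\[
\sv_v+\sv_v^\dagger=\sT(Z_v)-\textstyle\sum_a\sT(L_a).
\]
Also $\se_e+\se_e^\dagger=\sT(L)+\sT(L')$. Summing gives $V+V^\dagger=T^\vir$.

\medskip\noindent\emph{Step 2: the class $c_1(V)$.}
Every term of $Q_v$ lies in $\m^2$, except the terms $\ov{P_{123}}\tau_a\ov{\tau_b}$. If $\{a,b,c\}=\{1,2,3\}$, such a term has first Chern class $-|\la_a||\la_b|\,c_1(t_c)$. This is symmetric in $a,b$, so $c_1(Q_v)\equiv0$. As $u(Z)-Z\in\m^3$ for $Z\in R$, we get
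\begin{equation}\label{e61}
c_1(\sv_v)\equiv c_1\bigl(Z_v-\textstyle\sum_aL_a\bigr).
\end{equation}

On an edge $e$, put $n_a=c_1(N_a)$ and $h=c_1(Te)$. Riemann--Roch applied to (\ref{e44}) gives
\[
c_1(\se_e)=c_1(L+L')-|\la|^2\int_en_2n_3.
\]
Since $h+n_2+n_3+n_4=\ka$, we have
\[
c_2(X)|_e=n_2n_3+h\ka-h^2+n_4\ka-n_4(n_4+h).
\]
Here $\int_eh=2$, $\int_eh^2=0$ and $\int_en_4=m_4$. Also $\int_en_4(n_4+h)=2c_1\chi(e,N_4)$, by Riemann--Roch. So $\int_ec_2(X)\equiv\int_en_2n_3+m_4\ka$, and
\begin{equation}\label{e62}
c_1(\se_e)\equiv c_1(L+L')+|\la|\int_ec_2(X)+m_4|\la|\,\ka.
\end{equation}

Let $z=\sum_e|\la_e|[e]$ be the invariant 1-cycle of $F$. Adding (\ref{e61}) and (\ref{e62}), and using $\chi(\cO_X,F)=\sum_vZ_v$, we find
\begin{equation}\label{e63}
c_1(V)\equiv c_1\chi(\cO_X,F)+\int_zc_2(X)+\ka\sum_em_4|\la_e|.
\end{equation}

\medskip\noindent\emph{Step 3: $\int_zc_2(X)$ modulo $2\La$ depends only on $\beta$.}
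By (T2), the equivariant Chow groups of $C$ are generated by the $[C_v]$ over $\operatorname{Sym}\La$. So for two invariant 1-cycles $z,z'$ we can write
\[
z-z'=\sum_vp_v[C_v],\qquad\deg p_v=\dim C_v-1.
\]
If $z,z'$ are homologous, then $p_v=0$ whenever $C_v$ is a curve. If $\dim C_v=3$, then $\int_{C_v}c_2(X)=0$ for degree reasons. It remains to show that the integer $\int_\Sigma c_2(X)$ is even for each compact toric surface $\Sigma$.

The normal bundle of $\Sigma$ is a sum of two line bundles, whose nonequivariant first Chern classes are $l$ and $-l-c_1(\Sigma)$. Thus
\[
\int_\Sigma c_2(X)=c_2(\Sigma)-c_1(\Sigma)^2-l\cdot(l+c_1(\Sigma)).
\]
The last term is even by Riemann--Roch, as noted in \cite[\S2.4]{NP2}. The rest is even because $c_1(\Sigma)^2+c_2(\Sigma)=12$.

\medskip\noindent\emph{Step 4: conclusion.}
Let $F_0,F$ both have class $(\beta,n)$, so they have the same nonequivariant Chern character. Their equivariant Chern characters begin in codimension 3. By Riemann--Roch, the Chern character of $\chi(F_0,F-F_0)$ begins in degree $3+3-4=2$, so its first Chern class vanishes.

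By (\ref{e41}) and (\ref{e33}), the class $w(o(E))+c_1\chi(\cO_X,F)$ therefore depends only on $o,\beta,n$. By (\ref{e63}) and Step 3, so does
\[
w(o(E))+c_1(V)+\ka\sum_em_4|\la_e|.
\]
This class is $0$ or $\ka$. Taking $\epsilon=1$ or $\epsilon=-1$ accordingly proves (a).

\subsection{Proof of part (b)}

At a fixed point of the Hilbert scheme, the deformation and obstruction spaces have no $T$-invariants \cite[\S2.2]{Mo}. By part (a) and Lemma \ref{l33}, it is enough to compute $\nu(\sv_v)$ and $\nu(\se_e)$. Recall that $\nu$ adds up the coefficients of $(t_1t_2t_3t_4)^j$ for $j\ge0$. The next lemma uses the box-by-box induction of \cite{NP1,Mo}.

\begin{lem}\label{l61}
Let $d\ge2$, and let $\rho\subset\Z_{\ge0}^d$ be a finite downward closed set with character $Z$. The coefficients of $(t_1\cdots t_d)^j$, for $j\ge0$, in
\[
Z-Z\ov Z\prod_{i<d}(1-t_i^{-1})
\]
have sum $-\#\{b\in\rho:b_1=\cdots=b_{d-1}<b_d\}$.
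\end{lem}

\begin{proof}
Let $b$ be a maximal element of $\rho$, and put $Z'=Z-t^b$ and $\Pi=\prod_{i<d}(1-t_i^{-1})$. Adding the box $b$ changes the expression by
\[
t^b-\Pi\,t^{-b}Z'-\Pi\,t^b\ov Z.
\]
Write $\mathbf j=(j,\ldots,j)$ with $j\ge0$, and let $f$ run over $\{0,1\}^{d-1}\times\{0\}$.

The coefficient of $t^{\mathbf j}$ in $\Pi\,t^{-b}Z'$ is a signed count of the $f$ with $b+f+\mathbf j\in\rho\setminus\{b\}$. There are none, as $b$ is maximal.

The coefficient of $t^{\mathbf j}$ in $\Pi\,t^b\ov Z$ is the sum of $(-1)^{|f|}$ over the $f$ with $b-f-\mathbf j\in\rho$. As $\rho$ is downward closed, this condition just says $b-f-\mathbf j\ge0$. The sum is 1 if $b_1=\cdots=b_{d-1}=j\le b_d$, and 0 otherwise.

Finally, $t^b$ contributes 1 if all the $b_i$ are equal. So the total change is $-1$ if $b_1=\cdots=b_{d-1}<b_d$, and 0 otherwise. The lemma follows by induction.
\end{proof}

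Consider a vertex. The Laurent polynomial $Z^N-\sum_bY_b$ does not depend on $N$, and $D_a$ is the sum of this and the $Y_b$ with $b\ne a$. So in every monomial of $Q_v$, one exponent is within a bounded distance of $\pm N$, and at least two others are bounded. Hence $\nu(Q_v)=0$ for $N\gg0$. Lemma \ref{l61} with $d=4$, applied to (\ref{e43}), now gives
\[
\nu(\sv_v)=-\mu(\pi^N)+\textstyle\sum_a\mu(\pi_a^N)=-\sigma(\pi_v).
\]

Consider an edge. By (\ref{e44}), a monomial $t_2^{k_2}t_3^{k_3}t_4^{k_4}$ of $G$ contributes
\[
t_2^{k_2}t_3^{k_3}t_4^{k_4}\,\frac{1-t_1^{r+1}}{1-t_1},\qquad r=-m_2k_2-m_3k_3-m_4k_4,
\]
to $\se_e$. This can contain $(t_1t_2t_3t_4)^j$ only if $k_2=k_3=k_4=j$. In that case $r=2j$, and for $j\ge0$ the monomial occurs exactly once. So $\nu(\se_e)$ is the sum of the coefficients of $(t_2t_3t_4)^j$ in $G$ for $j\ge0$. Lemma \ref{l61} with $d=3$ gives
\[
\nu(\se_e)=-\#\{b\in\la_e:b_2=b_3<b_4\}.
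\]

Therefore $\nu(V)+\sum_em_4|\la_e|\equiv\sum_v\sigma(\pi_v)+\sum_e\sigma(\la_e)$ modulo 2. This proves (b).\qed

\end{document}
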